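\documentclass[11pt,oneside]{book}
\usepackage[T1]{fontenc}
\usepackage{lmodern,geometry,amsmath,amssymb,amsthm,enumitem}
\setenumerate[1]{label=\arabic*)}

\newtheorem{theorem}{Theorem}[chapter]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{nntheorem}{Theorem}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Gc}{\mathcal{G}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\tG}{\widetilde{G}}
\newcommand{\tH}{\widetilde{H}}
\newcommand{\tF}{\widetilde{F}}
\newcommand{\ox}{\otimes}
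\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Trd}{Trd}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Fil}{Fil}

\title{\bfseries Tate modules of abelian varieties\\ over $p$-adic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\chapter*{Introduction}
\addcontentsline{toc}{chapter}{Introduction}
\markboth{Introduction}{Introduction}

\section*{The Tate modules}

Let $p$ be a prime and $K$ a finite extension of $\Q_p$ whose residue
field has $q$ elements. We write $G_K\supset W_K\supset I_K$ for its
Galois, Weil and inertia groups. An element $w\in W_K$ acts on
$\overline{\F}_p$ by $x\mapsto x^{p^{\deg w}}$ for an integer $\deg w$,
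and we call $w$ a \emph{Frobenius} if $p^{\deg w}=q$. An abelian variety
$A$ of dimension $g$ over $K$ has, for each prime $\ell$, a Tate module
$V_\ell A$. This is a representation of $G_K$ of dimension $2g$ over
$\Q_\ell$.

Suppose that a representation $V$ of $G_K$ over $\Q_p$ becomes semistable
over a finite Galois extension $L$ of $K$, and let $L_0$ be the maximal
subfield of $L$ unramified over $\Q_p$. The $L_0$-vector space
\[
    D(V)=(B_{\mathrm{st}}\ox V)^{G_L}
\]
carries operators $\varphi$ and $N$ and a semilinear action of
$\Gal(L/K)$. Following Fontaine \cite{Fo}, the formula
\[
    r(w)=w\circ\varphi^{-\deg w}
\]
defines a linear representation $r$ of $W_K$, with $r(I_K)$ finite. We
say that $V$ is \emph{pure} if $r$ is semisimple and
\[
    D(V)=D_0\oplus D_1\oplus D_2,
\]
where the eigenvalues of a Frobenius on $D_i$ are algebraic integers with
all complex absolute values equal to $q^{i/2}$, and where $N:D_0\to D_2$
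is bijective. The Hodge--Tate weight of $\Q_p(1)$ is taken to be $1$.

The problem solved in this text is to decide which representations of
$G_K$ are Tate modules of abelian varieties over $K$.

\section*{Motivation}

Over a finite field the corresponding problem is solved by the theorem of
Honda and Tate. Over a $p$-adic field, Volkov \cite{Vo2} found necessary
and sufficient conditions for $V\cong V_pA$ under four restrictions: the
field is $\Q_p$, the prime $p$ is odd, the reduction is potentially good,
and inertia acts tamely. The last one makes $r(I_K)$ cyclic.

The further results known to us concern either dimension one or the
abstract group $r(I_K)$. The representations attached to elliptic curves
over $\Q_p$ are listed in \cite{Vo1} for $p\geq5$, and in \cite{Bo} for
$p=3$ and potentially good reduction. Their inertial types are listed in
\cite{DFV}. Silverberg and Zarhin \cite{SZ} asked which groups occur as
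$r(I_K)$ in a given dimension, and Philip \cite{Ph} has answered this
when the field is allowed to depend on the group.

Our starting point is that the Weil group acts through a group of the
kind studied by Bujard \cite{Bu}. To understand a finite subgroup $F$ of
an extended Morava stabilizer group, he replaces its semilinear action by
the linear action of a central extension $\tF$ of $F$ by $\Z$, whose
generator acts as a Frobenius endomorphism. Existence then becomes a
question of embedding one algebra into another. He answers it by
comparing Hasse invariants, which he computes along a chain
\[
    \text{cyclic group}\ \subset\ \text{its centralizer}\ \subset\
    \text{its normalizer}.
\]
We apply this method to $\Gal(L/K)$, with the endomorphism algebra of an
abelian variety in place of a local division algebra. It needs no list of
the possible inertia groups, and this is what gives access to the wild
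case.

\section*{Overview}

The main result holds for all $p$ and $K$, in every dimension and for
every type of reduction.

\begin{nntheorem}
A representation $V$ of $G_K$ over $\Q_p$ is isomorphic to $V_pA$ for an
abelian variety $A$ over $K$ if and only if the following conditions
hold.
\begin{enumerate}
  \item It is potentially semistable with Hodge--Tate weights in
  $\{0,1\}$, and has a nondegenerate alternating equivariant pairing
  $V\times V\to\Q_p(1)$.
  \item It is pure, and the character of $r$ has rational values.
  \item This character is realizable over $\Q_\ell$ for each prime
  $\ell\neq p$ such that
  \[
      v_\ell(|r(I_K)|)>v_\ell(q-1).
  \]
\end{enumerate}
\end{nntheorem}

\noindent One may also prescribe the pairing and an algebra of
endomorphisms (theorem \ref{main}). The third condition is empty when
$r(I_K)$ is a $p$-group, and it follows from the other two when
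$\dim V=2$ (theorem \ref{elliptic}). It cannot be dropped in general
(example \ref{counter}).

For the second result, let $\theta$ be an irreducible character of $W_K$,
with finite image on inertia, whose Frobenius eigenvalues are Weil
$q$-numbers. The image of $W_K$ spans a simple $\Q$-algebra $S_\theta$
with center $Z=\Q(\theta)$, and some power $w^s$ of a Frobenius acts as
a scalar $\pi\in Z$. Let $n(\theta)$ be the least common denominator, as
$v$ runs over the places of $Z$, of
\[
    \inv_v(S_\theta)-
    \begin{cases}
        \frac12 & \text{if } v \text{ is real},\\[1ex]
        \frac{v(\pi)}{v(q^s)}\,[Z_v:\Q_p] & \text{if } v\mid p,\\[1ex]
        0 & \text{otherwise}.
    \end{cases}
\]
Let $\mathrm{Sp}_2$ be the Weil--Deligne representation of a Tate curve.

\begin{nntheorem}
For any prime $\ell$, the Weil--Deligne representations attached to the
$\ell$-adic Tate modules of abelian varieties over $K$ are exactly the
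finite sums
\[
    (Y\ox\mathrm{Sp}_2)\ \oplus\ \bigoplus_\theta\theta^{\oplus m_\theta},
\]
where $Y$ is a representation of $G_K$ over $\Q$ with finite image, and
$m_\theta$ is a multiple of $n(\theta)$ which depends only on the Galois
conjugacy class of $\theta$.
\end{nntheorem}

In chapter 1, we use Bujard's chains to compute Schur indices away from
$p$. In chapter 2, we classify polarized abelian varieties over a finite
field with an action of an extended finite group. In chapter 3, we lift
them to characteristic zero and add a toric part. In chapter 4, we
descend to $K$, prove both theorems and give examples. The classical
results that we quote are stated in the appendix.

The order of the steps in the case of good reduction (special fiber,
polarization, lifting, descent) is that of Volkov, and our third
condition replaces her condition of ``Tate type''. The action of the Weil
group by quasi-isogenies, and with it the necessity of the conditions,
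goes back to Serre and Tate \cite{ST} and Raynaud \cite{Ra}; see also
Noot \cite{No}. What is new is sufficiency without the four restrictions.


\chapter{Extended finite groups}

All representations in this chapter are of finite dimension over a field
of characteristic zero.

\section{The groups and their characters}

\begin{definition}
An \emph{extended finite group} is a group $\tG$ with a homomorphism
$\deg:\tG\to\Z$ whose kernel $I$ is finite, and with a central element
$z$ of degree $d>0$. We set $G=\tG/\langle z\rangle$, a finite group.
\end{definition}

\begin{example}\label{groups}
In \cite{Bu}, $\tG$ is the preimage of a finite subgroup of the $n$-th
extended Morava stabilizer group in the division algebra of invariant
$1/n$ over $\Q_p$. There $\deg$ is $n$ times the valuation, and $z=pu$
for a unit $u$.

If $L/K$ is a finite Galois extension, then $\tG=W_K/I_L$ is an extended
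finite group, with $z$ the class of a Frobenius of $L$. This element is
central because $[W_K,W_L]\subset I_K\cap W_L=I_L$. Here $G=\Gal(L/K)$,
the group $I$ is its inertia subgroup, and $L$ has residue field
$\F_{p^d}$.
\end{example}

We only consider representations of $\tG$ on which $z$ acts semisimply.
By Maschke's argument they are semisimple, hence determined by their
characters. A character is \emph{realizable} over a field $k$ if it is
that of a representation over $k$. For an irreducible character $\theta$
over $\overline{\Q}$, we let $S_\theta$ be the $\Q$-algebra spanned by the
image of $\tG$. It is simple with center $\Q(\theta)$.

\section{Chains of extensions}

The next result produces the chain and the crossed product of
\cite[sections 2.2 and 2.6]{Bu} from an arbitrary simple module. The
passage to a subgroup is the usual Brauer--Witt reduction; for a much
more general form of it see \cite{AR}.

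\begin{proposition}\label{chain}
Assume that $G$ is supersolvable, and let $U$ be a simple
$k[\tG]$-module. There are a subgroup $\tH$ containing $z$ and a simple
$k[\tH]$-submodule $U'\subset U$, with
$\End_{\tH}(U')\cong\End_{\tG}(U)$, such that the image $\tF$ of $\tH$ in
$GL(U')$ has a chain of normal subgroups
\[
    F_0\ \subset\ \tF_1=C_{\tF}(F_0)\ \subset\ \tF
\]
with the following properties.
\begin{enumerate}
  \item The group $F_0$ is cyclic and lies in the image of $I\cap\tH$.
  \item The group $\tF_1$ spans a field $M$ over $k$, on which
  $\Gamma=\tF/\tF_1$ acts faithfully.
  \item The algebra spanned by $\tF$ is the crossed product whose class
  is the image of the class of $\tF$ under
  $H^2(\Gamma,\tF_1)\to H^2(\Gamma,M^\times)$.
\end{enumerate}
\end{proposition}

\begin{proof}
If the restriction of $U$ to a normal subgroup is not isotypic, replace
$U$ by an isotypic component and $\tG$ by its stabilizer. By Clifford's
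theorem $U$ is induced from this component. Since endomorphisms preserve
the component, the endomorphism algebra does not change. After finitely
many steps we reach $U'$ and $\tH$ such that each normal subgroup of
$\tF$ acts isotypically. Each abelian normal subgroup then spans a field.

Let $J$ be the image of $I\cap\tH$, and let $F_0$ be maximal among the
abelian subgroups of $J$ that are normal in $\tF$. As a finite subgroup
of a field it is cyclic. The group $\tF/F_0$ is supersolvable. If its
finite normal subgroup $C_J(F_0)/F_0$ were non-trivial, it would contain
a subgroup of prime order normal in $\tF/F_0$, and the preimage of the
latter would be abelian. So $C_J(F_0)=F_0$ by maximality.

It follows that $\tF_1/F_0$ embeds in the cyclic group $\tF/J$. Hence
$\tF_1$ is abelian and spans a field $M$. The group $\Gamma$ acts
faithfully on $F_0$, and therefore on $M$. The crossed product in 3) maps
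onto the span of $\tF$, and this map is injective because a crossed
product is simple.
\end{proof}

\begin{theorem}\label{automatic}
Let $\ell$ be a prime that does not divide the order of $[\tG,I]$. Let
$\chi$ be a character of $\tG$ with values in $\Q_\ell$, for which the
eigenvalues of $z$ are $\ell$-adic units. Then $\chi$ is realizable over
$\Q_\ell$.
\end{theorem}

\begin{proof}
Assume first that $G$ is supersolvable. Let $U$ be a simple
$\Q_\ell[\tG]$-module on which $z$ has unit eigenvalues, and apply
proposition \ref{chain}. The group $[\tF,F_0]$ has order prime to $\ell$,
so $\Gamma$ fixes the $\ell$-Sylow subgroup of $F_0$. Thus $M$ is
generated over $M^\Gamma$ by roots of unity of order prime to $\ell$, and
$M/M^\Gamma$ is unramified. Each element of $\tF$ has a power in the
image of $\langle z\rangle$, so $\tF_1\subset\Oc_M^\times$. Since
$H^2(\Gamma,\Oc_M^\times)=0$, the crossed product splits and $\End(U)$ is
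commutative. Hence the character of $U$ is the sum of one Galois orbit of
irreducible characters, each taken once. The character $\chi$ is a sum of
such orbits, so it is realizable.

In general, Solomon's induction theorem \cite[theorem 8.10]{Is} gives
$1_G=\sum_H a_H\Ind_H^G1_H$ with $a_H\in\Z$, where each $H$ has a cyclic
normal subgroup of prime power index. Such an $H$ is supersolvable. If
$\tH$ denotes its preimage, then
\[
    \chi=\sum_H a_H\Ind_{\tH}^{\tG}(\chi|_{\tH}).
\]
By the first case, $\chi$ is an integral combination of characters of
simple $\Q_\ell[\tG]$-modules. Distinct simple modules have no absolutely
irreducible constituent in common, so the coefficients are non-negative.
\end{proof}

\begin{corollary}\label{fewprimes}
For $\tG=W_K/I_L$, theorem \ref{automatic} applies to every prime
$\ell\neq p$ with $v_\ell(|I|)\leq v_\ell(q-1)$.
\end{corollary}

\begin{proof}
The quotient of $I$ by its $p$-Sylow subgroup is cyclic, and a Frobenius
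acts on it by the $q$-th power. The image of $[\tG,I]$ in this quotient
therefore consists of $(q-1)$-th powers.
\end{proof}

When $I$ is cyclic, the remaining indices are given by a norm, as in
\cite[section 4.1]{Bu}.

\begin{proposition}\label{cyclic}
Let $I$ be cyclic and let $\theta$ be an irreducible character which is
faithful on $I$. Let $w$ generate $\tG/I$, let $s$ be the order of its
action on $I$, and let $\beta\in Z=\Q(\theta)$ be the scalar by which
$w^s$ acts. If $\beta$ is a unit at a place $v\mid\ell$, then the index of
$S_\theta$ at $v$ is the order of
\[
    N_{Z_v/\Q_\ell}(\beta)\quad\text{in}\quad(\Z/\ell^a)^\times,
    \qquad a=v_\ell(|I|).
\]
\end{proposition}

\begin{proof}
The group $I$ spans a cyclotomic field $\Q(\zeta)$ in $S_\theta$, and the
subfield $E$ fixed by $w$ is central. So $S_\theta$ is the cyclic algebra
$(\Q(\zeta)\ox_EZ,\,w,\,\beta)$. Its index at $v$ is the order of the norm
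residue symbol of $\beta$ acting on $\zeta$. By functoriality, this
symbol acts as that of the unit $c=N_{Z_v/\Q_\ell}(\beta)$ of $\Q_\ell$.
The latter fixes the roots of unity of order prime to $\ell$ and raises
those of $\ell$-power order to the power $c^{-1}$.
\end{proof}


\chapter{A classification over finite fields}

We fix $d\geq1$, and write $L_0$ for the unramified extension of degree
$d$ of $\Q_p$. For an abelian variety $B$ over $\F_{p^d}$, we let
$\DD(B)$ be the isocrystal over $L_0$ dual to $H^1_{\mathrm{cris}}(B)$. It
is covariant in $B$, its slopes lie in $[-1,0]$, and the Frobenius
endomorphism of $B$ acts on it as $\varphi^{-d}$. We write $\Hom^0$ and
$\End^0$ for $\Hom\ox\Q$ and $\End\ox\Q$. A \emph{quasi-polarization} is
a positive rational multiple of a polarization.

\section{Algebras with a positive involution}

Let $R$ be a semisimple $\Q$-algebra of finite dimension with an
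involution $*$ which is \emph{positive}, that is $\Trd_{R/\Q}(aa^*)>0$ for
$a\neq0$. Then $R\ox\R$ is a product of matrix algebras over $\R$,
$\mathbb{C}$ or $\mathbb{H}$, with $*$ the conjugate transpose. In
particular $*$ preserves each simple factor $S$ of $R$. The center of $S$
is either totally real and fixed by $*$, or a CM field on which $*$ is
complex conjugation (\cite[section 21]{Mu}).

The characters of $R\ox\overline{\Q}$-modules that take rational values
on $R$ are the sums
\[
    \chi=\sum_Sm_S\Trd_{S/\Q},\qquad m_S\in\Z_{\geq0}.
\]
We call them \emph{rational}. A bilinear form $\psi$ on a module is
\emph{compatible} if $\psi(ax,y)=\psi(x,a^*y)$. We call $\chi$
\emph{symplectic}, respectively \emph{orthogonal}, if its module over an
algebraically closed field has a nondegenerate compatible form which is
alternating, respectively symmetric.

\begin{example}\label{positive}
Let $\theta$ be an irreducible character of $\tG$ on which $z$ acts by a
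Weil $p^d$-number. For each complex conjugate of $\theta$, its twist by
$w\mapsto p^{-\deg w/2}$ has bounded image and is therefore unitary. The
Hermitian adjoint of $w$ is then
\[
    w^*=p^{\deg w}w^{-1}.
\]
So this formula defines a positive involution on $S_\theta$.
\end{example}

\begin{lemma}\label{real}
A rational character is symplectic if and only if $m_S$ is even for each
$S$ that is split at a real place of its center. It is orthogonal if and
only if $m_S$ is even for each $S$ that is ramified at a real place.
\end{lemma}

\begin{proof}
If the center of $S$ is a CM field, the absolutely irreducible
constituents of $S$ fall into dual pairs of equal multiplicity. Hyperbolic
forms of both kinds then exist. If the center is totally real, each
constituent has a compatible form, unique up to a scalar. It is symmetric
when $S$ is split at the corresponding place, and alternating otherwise.
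A compatible form on the isotypic component is the tensor product of this
form with a form on the multiplicity space, which has dimension $m_S$.
Both assertions follow.
\end{proof}

\section{Existence and uniqueness}

We now assume given a central element $z\in R$, integral over $\Z$, with
$zz^*=p^d$.

\begin{definition}
An \emph{$R$-variety} is an abelian variety $B$ over $\F_{p^d}$ with a
homomorphism $R\to\End^0(B)$ sending $z$ to the Frobenius endomorphism.
An \emph{$R$-isocrystal} is an isocrystal $D$ over $L_0$ with a
homomorphism $R\to\End_\varphi(D)$ sending $z$ to $\varphi^{-d}$. Their
characters are the traces over $L_0$ on $\DD(B)$ and on $D$.
\end{definition}

For a simple factor $S$ with center $Z$, the image $\pi\in Z$ of $z$ is a
Weil $p^d$-number. Let $B_\pi$ and $\Ec_\pi$ be as in theorem \ref{HT},
and define the central simple $Z$-algebra
\[
    \Lambda_S=S\ox_{\Q(\pi)}\Ec_\pi^{\mathrm{op}}.
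\]
We let $n(S)$ be its index and $n_v(S)$ its index at a place $v$. By
theorems \ref{HT} and \ref{ABHN}, the integer $n(S_\theta)$ is the
$n(\theta)$ of the introduction.

\begin{proposition}\label{morita}
Let $\chi$ be a rational character of $R$.
\begin{enumerate}
  \item It is the character of an $R$-variety if and only if $n(S)$
  divides $m_S$ for all $S$.
  \item For $\ell\neq p$, it is realizable over $\Q_\ell$ if and only if
  $n_v(S)$ divides $m_S$ for all $S$ and all $v\mid\ell$.
  \item It is the character of an $R$-isocrystal if and only if $n_v(S)$
  divides $m_S$ for all $S$ and all $v\mid p$.
\end{enumerate}
The $R$-variety is unique up to isogeny, and the $R$-isocrystal up to
isomorphism.
\end{proposition}

\begin{proof}
We may assume $R=S$. Let $P$ be the minimal polynomial of $\pi$ and $t$
the degree of $\Ec_\pi$. Recall that the reduced dimension of a module
over a central simple algebra is its dimension over the center divided by
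the degree. It determines the module, and its values are the multiples of
the index.

1) The functor $\Hom^0(B_\pi,-)$ is an equivalence from the abelian
varieties isogenous to powers of $B_\pi$ to right $\Ec_\pi$-modules. It
thus takes $S$-varieties up to isogeny to $\Lambda_S$-modules. It
multiplies traces of endomorphisms by $t$, because $a\in\Ec_\pi$ has trace
$\Trd_{\Ec_\pi/\Q}(a)$ on $\DD(B_\pi)$ and $t$ times this trace on
$\Ec_\pi$. On a $\Lambda_S$-module of reduced dimension $m$, the trace of
$S$ over $\Q$ is $mt\Trd_{S/\Q}$. The corresponding $S$-variety therefore
has character $m\Trd_{S/\Q}$.

2) The algebra $\Ec_\pi$ is split above $\ell$, so $n_v(S)$ is the local
index of $S$.

3) The isocrystals killed by $P(\varphi^{-d})$ are the modules over
$L_0[\varphi^{\pm1}]/(P(\varphi^{-d}))$. This is a product of cyclic
algebras with center $\Q(\pi)\ox\Q_p$. By theorem \ref{HT}, the module
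$\DD(B_\pi)$ has endomorphism algebra $\Ec_\pi\ox\Q_p$; in particular it
is faithful. Hence $\Hom_\varphi(\DD(B_\pi),-)$ is a Morita equivalence,
and takes $S$-isocrystals to modules over
\[
    \Lambda_S\ox\Q_p=\prod_{v\mid p}\Lambda_S\ox_ZZ_v.
\]
It multiplies traces by $t$, since every object is a summand of a power
of $\DD(B_\pi)$. So the character $m\Trd_{S/\Q}$ corresponds to reduced
dimension $m$ over each factor.
\end{proof}

\begin{theorem}\label{finite}
Let $D$ be an $R$-isocrystal whose character is rational, symplectic, and
realizable over $\Q_\ell$ for all $\ell\neq p$. Then $D\cong\DD(B)$ for
an $R$-variety $B$.
\end{theorem}

\begin{proof}
By proposition \ref{morita}, $n_v(S)$ divides $m_S$ at all finite places.
The algebra $\Ec_\pi$ is ramified at every real place. Thus at a real
place $v$ of $Z$ we have $n_v(S)=2$ exactly when $S$ is split, and then
$m_S$ is even by lemma \ref{real}. By theorem \ref{ABHN}, $n(S)$ divides
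$m_S$. Proposition \ref{morita} now gives $B$, and its uniqueness
statement gives the isomorphism.
\end{proof}

\section{Polarizations}

By a \emph{pairing} on an isocrystal we mean an alternating form which
commutes with $\varphi$ and has values in $D(\Q_p(1))$. A symmetric
element $\lambda\in\Hom^0(B,B^\vee)$ defines a pairing $\psi_\lambda$ on
$\DD(B)$.

\begin{proposition}\label{polar}
Let $B$ be an $R$-variety and $\psi$ a nondegenerate compatible pairing
on $\DD(B)$. There are a quasi-polarization $\lambda$ and an automorphism
$h$ of the $R$-isocrystal $\DD(B)$ such that
$\psi_\lambda(x,y)=\psi(hx,hy)$.
\end{proposition}

\begin{proof}
Let $\Sc$ be the $\Q$-vector space of symmetric $\lambda$ such that
$a^\vee\lambda=\lambda a^*$ for all $a\in R$. By theorem \ref{HT},
$\Sc\ox\Q_p$ is the space of all compatible pairings.

The ample cone is open, convex and stable under pullback by
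$(\End^0(B)\ox\R)^\times$ (\cite[section 21]{Mu}). The group of
$u\in R\ox\R$ with $uu^*=1$ is compact and spans $R\ox\R$. Averaging a
polarization over this group shows that $\Sc\ox\R$ meets the ample cone.

By weak approximation, $\Sc$ therefore contains quasi-polarizations
$\lambda$ with $\psi_\lambda$ arbitrarily close to $\psi$. Write
$\psi_\lambda(x,y)=\psi(x,cy)$. Then $c$ commutes with $\varphi$ and $R$,
is self-adjoint for $\psi$, and is close to $1$. The binomial series gives
a square root $h$ of $c$ with the same properties.
\end{proof}

The toric part will need the following analogue, in which $z$ plays no
role.

\begin{proposition}\label{lattice}
Let $R$ have a positive involution, and let $U$ be an $R\ox\Q_p$-module
with a nondegenerate compatible symmetric form $b$. Assume that its
character is rational and realizable over $\Q_\ell$ for all $\ell\neq p$.
Then $U=Y\ox\Q_p$ for an $R$-submodule $Y$ on which $b$ is rational and
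positive definite.
\end{proposition}

\begin{proof}
Each local index of $S$ divides $m_S$. At the finite places this is the
hypothesis, and at the real places it is lemma \ref{real}. By theorem
\ref{ABHN} we have $U=Y'\ox\Q_p$ for an $R$-module $Y'$. Averaging as
above gives a positive definite compatible form on $Y'\ox\R$. By weak
approximation, $Y'$ has a positive definite compatible form $b'$ which is
$p$-adically close to $b$. As before $b'(x,y)=b(hx,hy)$ for an
automorphism $h$ of $U$, and we take $Y=hY'$.
\end{proof}


\chapter{On abelian varieties with semistable reduction}

In this chapter $L$ is a finite extension of $\Q_p$ with residue field
$\F_{p^d}$, and all representations are those of $G_L$. An abelian scheme
$\Bc$ over $\Oc_L$ has a special fiber $\Bc_0$, and
$D(V_p\Bc)=\DD(\Bc_0)$ by theorem \ref{Hodge}.

\section{Good reduction}

\begin{proposition}\label{good}
\leavevmode
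\begin{enumerate}
  \item A homomorphism $f:V_p\Bc\to V_p\Bc'$ comes from
  $\Hom^0(\Bc,\Bc')$ if and only if $D(f)$ comes from
  $\Hom^0(\Bc_0,\Bc'_0)$.
  \item Let $V$ be crystalline with weights in $\{0,1\}$ and with a
  nondegenerate alternating pairing $\psi$ into $\Q_p(1)$. Suppose given
  an isomorphism $(D(V),\psi)\cong(\DD(B),\psi_\lambda)$, where $\lambda$
  is a quasi-polarization of an abelian variety $B$ over $\F_{p^d}$. Then
  $(V,\psi)$ is the Tate module of a quasi-polarized abelian scheme $\Bc$,
  in such a way that the given isomorphism comes from a quasi-isogeny
  $\Bc_0\to B$.
\end{enumerate}
\end{proposition}

\begin{proof}
1) Suppose that $D(f)$ comes from $f_0$. After multiplication by an
integer, $f_0$ is a homomorphism, and by theorem \ref{Hodge} the map $f$
comes from a homomorphism of $p$-divisible groups. The latter lifts
$f_0[p^\infty]$ because $\DD$ is faithful. Theorem \ref{SerreTate} lifts
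$f_0$ to $\Bc\to\Bc'$. The converse is clear.

2) By theorem \ref{Hodge} we have $V=V_p\Gc$ for a $p$-divisible group
$\Gc$ over $\Oc_L$. The given isomorphism is a quasi-isogeny
$\Gc_0\to B[p^\infty]$, and after replacing $B$ by an isogenous variety it
is an isomorphism. For a suitable integer $c>0$, the map $c\lambda$ is a
polarization and $c\psi$ comes from a homomorphism $\Gc\to\Gc^\vee$, which
lifts $c\lambda$. We conclude by theorem \ref{SerreTate}.
\end{proof}

\section{Adding a toric part}

A \emph{split $1$-motive} is a homomorphism $M=[Y\to E(L)]$, where $Y$ is
a free abelian group of finite rank and $E$ is an extension
\[
    0\longrightarrow T\longrightarrow E\longrightarrow\Bc\longrightarrow0
\]
over $\Oc_L$ of an abelian scheme by a split torus. Let $X$ be the
character group of $T$. We have $E(L)=E(\Oc_L)T(L)$, so the valuation of
$L$ extends to a map $v:E(L)\to X^\vee$ with kernel $E(\Oc_L)$.

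The representation $V_pE$ is crystalline. The Tate module $V_pM$ is the
extension of $Y\ox\Q_p$ by $V_pE$ given by the Kummer map
\[
    \kappa:E(L)\ox\Q\longrightarrow H^1(G_L,V_pE).
\]
If a class in this group defines a semistable extension of $\Q_p$ by
$V_pE$, then the operator $N$ of the extension is given by an element of
\[
    D(V_pE)^{\varphi=1/p}=X^\vee\ox\Q_p.
\]
We call it the \emph{monodromy} of the class; it is linear in the class.
Every class in $H^1(G_L,\Q_p(1))=\widehat{L^\times}\ox\Q$ is semistable,
where the hat denotes $p$-adic completion. We normalize $N$ so that its
monodromy is its valuation.

\begin{lemma}\label{kummer}
The map $\kappa$ is injective. Its image consists of the semistable
classes with monodromy in $X^\vee\ox\Q$, and the monodromy of $\kappa(x)$
is $v(x)$.
\end{lemma}

\begin{proof}
For a torus this holds because
$L^\times\ox\Q\subset\widehat{L^\times}\ox\Q$ is the subgroup of elements
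with rational valuation. For an abelian scheme it is the theorem of Bloch
and Kato (theorem \ref{Hodge}.3).

In general $(V_p\Bc)^{G_L}=0$, so we have an exact sequence
\[
    0\longrightarrow H^1(G_L,V_pT)\longrightarrow H^1(G_L,V_pE)
    \longrightarrow H^1(G_L,V_p\Bc),
\]
and injectivity follows from the two special cases. A point of $E(\Oc_L)$
defines a $1$-motive over $\Oc_L$, hence a $p$-divisible group, so its
class is crystalline. This gives the formula for the monodromy.

Finally, let $c$ be a semistable class with rational monodromy. Its image
in $H^1(G_L,V_p\Bc)$ has $N=0$, so it is the class of an element of
$\Bc(\Oc_L)\ox\Q$. Lift this element to $x\in E(\Oc_L)\ox\Q$. Then
$c-\kappa(x)$ lies in $H^1(G_L,V_pT)$ and has rational valuation, so it
comes from $T(L)\ox\Q$.
\end{proof}

\begin{definition}
A \emph{marking} of a semistable representation $V$ is a filtration
$V_2\subset V_1\subset V$ together with isomorphisms
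\[
    V/V_1\cong Y\ox\Q_p,\qquad V_1/V_2\cong V_p\Bc,\qquad
    V_2\cong X^\vee\ox\Q_p(1),
\]
where $X$ and $Y$ are $\Q$-vector spaces with trivial action and $\Bc$ is
an abelian scheme, such that $N$ maps $Y$ into $X^\vee$. A homomorphism of
marked representations is \emph{rational} if its three graded pieces come
from $\Hom(Y,Y')$, $\Hom^0(\Bc,\Bc')$ and $\Hom(X',X)$.
\end{definition}

The eigenvalues of $\varphi^{-d}$ on the three pieces have absolute values
$1$, $p^{d/2}$ and $p^d$. So there is no non-zero homomorphism between
pieces of different kinds, and every homomorphism respects the
filtrations. By lemma \ref{kummer}, each $V_pM$ is marked.

\begin{theorem}\label{marked}
The functor $M\mapsto V_pM$ is an equivalence from split $1$-motives up
to isogeny to marked representations with rational homomorphisms.
\end{theorem}

\begin{proof}
By the Barsotti--Weil formula, an extension $E$ of $\Bc$ by $T$ is the
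same as a homomorphism $X\to\Bc^\vee(L)$. The Tate module of this dual
$1$-motive is $(V_pE)^\vee(1)$. Lemma \ref{kummer} for $\Bc^\vee$
therefore shows that
\begin{equation}
    \Ext(\Bc,T)\ox\Q\longrightarrow\Ext^1_{G_L}(V_p\Bc,V_pT)
    \tag{$\ast$}
\end{equation}
is injective, with image the semistable extensions.

Let $V$ be marked. By ($\ast$), after choosing a suitable lattice in $X$,
we have $V_1=V_pE$ for some $E$. By lemma \ref{kummer}, the extension $V$
of $Y\ox\Q_p$ by $V_pE$ comes from a map $Y\to E(L)\ox\Q$. On a suitable
lattice this map lifts to $E(L)$, which gives $M$ with $V_pM\cong V$.

Now let $f:V_pM\to V_pM'$ be rational. We may multiply $f$ by non-zero
integers. Its graded pieces then come from homomorphisms $f_Y$, $f_\Bc$
and $f_T$. The existence of $f$ shows that the pushout of $E$ along $f_T$
and the pullback of $E'$ along $f_\Bc$ have the same image under ($\ast$).
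So, after scaling, $f_T$ and $f_\Bc$ come from a homomorphism
$f_E:E\to E'$. It agrees with $f$ on $V_pE$, because the graded pieces
agree.

In the same way, the two maps $Y\to E'(L)$ given by $f_E$ and by $f_Y$
have the same Kummer class. They coincide after scaling, by lemma
\ref{kummer}. The resulting morphism $M\to M'$ has the same graded pieces
as $f$, hence induces $f$. Faithfulness is clear.
\end{proof}

\begin{corollary}\label{semistable}
There is a universal sign $\varepsilon$ with the following property. Let
$V$ be marked, and let $\psi$ be a nondegenerate alternating pairing on
$V$ with values in $\Q_p(1)$. Assume that $\psi$ identifies $Y$ with $X$,
that it comes from a quasi-polarization on $V_p\Bc$, and that
$\varepsilon\psi(Ny,y')$ is positive definite on $Y$. Then $(V,\psi)$,
with its marking, is the Tate module of a quasi-polarized abelian variety
over $L$ with split semistable reduction.

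Moreover, the rational homomorphisms between the Tate modules of two such
varieties are those that come from $\Hom^0$.
\end{corollary}

\begin{proof}
Write $V=V_pM$. The map $V\to V^\vee(1)=V_p(M^\vee)$ given by $\psi$ is
rational. By theorem \ref{marked}, a positive multiple of it comes from a
morphism $\lambda:M\to M^\vee$. This morphism is symmetric, since $\psi$
is alternating and $V_p$ is faithful. By lemma \ref{kummer}, the form
$\langle v(y),\lambda y'\rangle$ is a positive multiple of
$\varepsilon\psi(Ny,y')$, where $\varepsilon$ depends only on the sign
convention for the Weil pairing. Thus $\lambda$ is a polarization. Both
assertions now follow from theorems \ref{uniform} and \ref{marked}.
\end{proof}


\chapter{On the Tate modules of abelian varieties over $K$}

We return to the field $K$. For a finite Galois extension $L/K$ we use
the extended finite group $\tG=W_K/I_L$ of example \ref{groups}.

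\section{Descent}

Let $D$ be an isocrystal over $L_0$. The formula
$r(w)=w\circ\varphi^{-\deg w}$ is a bijection between the semilinear
actions of $G$ on $D$ that commute with $\varphi$ and the linear actions
$r$ of $\tG$ that commute with $\varphi$ and satisfy $r(z)=\varphi^{-d}$.

Let $A'$ be an abelian variety over $L$, and suppose that the action of
$G_L$ on $V=V_pA'$ is extended to $G_K$. An element $\gamma\in G_K$ sends
torsion points of $A'$ to torsion points of its conjugate
${}^\gamma\!A'$. We define
\[
    \beta_\gamma:V_p({}^\gamma\!A')\longrightarrow V_pA',\qquad
    {}^\gamma x\longmapsto\gamma\cdot x.
\]
This isomorphism is $G_L$-equivariant and depends only on the image of
$\gamma$ in $G$.

\begin{lemma}\label{descent}
If each $\beta_\gamma$ comes from a quasi-isogeny, then there are an
abelian variety $A$ over $K$ and a quasi-isogeny $A_L\to A'$ inducing a
$G_K$-isomorphism $V_pA\cong V$.
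\end{lemma}

\begin{proof}
We argue as in \cite[section 8]{Ri}. The Weil restriction of $A'$ to $K$
becomes $\prod_{\gamma\in G}{}^\gamma\!A'$ over $L$. Its Tate module is
$\Ind_{G_L}^{G_K}V=\Q_p[G]\ox V$. The $G_K$-equivariant projector onto the
summand $V$ has the matrix
$(|G|^{-1}\beta_\gamma^{-1}\beta_\delta)_{\gamma,\delta}$. So it comes from
an idempotent of $\End^0$ over $L$. This idempotent is Galois invariant,
as $V_p$ is faithful. We take for $A$ the image of a multiple of it.
\end{proof}

\begin{lemma}\label{linear}
If $A'$ is the generic fiber of an abelian scheme $\Bc$, then all
$\beta_\gamma$ come from quasi-isogenies if and only if
$r(\tG)\subset\End^0(\Bc_0)$.
\end{lemma}

\begin{proof}
Lift $\gamma$ to $w\in\tG$ of degree $j\geq0$. The special fiber of
${}^\gamma\Bc$ is $\Bc_0^{(p^j)}$, with isocrystal
$L_0\ox_{\gamma}\DD(\Bc_0)$. The map $D(\beta_\gamma)$ sends $1\ox x$ to
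$\gamma x$. The relative Frobenius
$\mathrm{Fr}^j:\Bc_0\to\Bc_0^{(p^j)}$ induces
$x\mapsto1\ox\varphi^{-j}x$. Therefore
\[
    r(w)=D(\beta_\gamma)\circ\DD(\mathrm{Fr}^j).
\]
Since $\mathrm{Fr}^j$ is an isogeny, the lemma follows from proposition
\ref{good}.1.
\end{proof}

\section{The $p$-adic representations}

Let $C$ be a semisimple $\Q$-algebra of finite dimension with a positive
involution. The main case is $C=\Q$.

\begin{theorem}\label{main}
Let $V$ be a representation of $G_K$ over $\Q_p$ with a commuting action
of $C$. Let $\psi:V\times V\to\Q_p(1)$ be a nondegenerate alternating
equivariant pairing compatible with $C$. These data come from an abelian
variety $A$ over $K$, with a quasi-polarization and a homomorphism
$C\to\End^0(A)$, if and only if
\begin{enumerate}
  \item $V$ is potentially semistable with Hodge--Tate weights in
  $\{0,1\}$,
  \item $V$ is pure, and the character $c\ox w\mapsto\tr(c\,r(w))$ has
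  rational values, and
  \item this character of $C\ox\Q[W_K]$ is realizable over $\Q_\ell$ for
  all $\ell\neq p$.
\end{enumerate}
If $C=\Q$, it is enough to check 3) when
$v_\ell(|r(I_K)|)>v_\ell(q-1)$.
\end{theorem}

\begin{proof}
We begin with necessity. By the semistable reduction theorem, $A$ has
split semistable reduction over some finite Galois extension $L$. By
theorem \ref{uniform} and lemma \ref{kummer}, the restriction of $V$ to
$G_L$ is semistable and marked, and $N$ maps $Y$ bijectively to $X^\vee$.
The actions of $G_K$ and $C$ on the outer graded pieces come from actions
on $Y$ and $X$. By lemma \ref{linear}, $\tG$ and $C$ act on the middle
piece of $D(V)$ through $\End^0(\Bc_0)$. By theorem \ref{HT}, $z$ is
semisimple there with Weil eigenvalues, and the character is rational and
equal to that of $V_\ell\Bc_0$. This gives 1), 2) and 3).

Now assume the three conditions. A power of a Frobenius commutes with
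$r(I_K)$. Its eigenvalues on $D_0$ are roots of unity, by Kronecker's
theorem. We may therefore choose $L$ such that $I_L$ is the kernel of
$r|_{I_K}$ and $z$ acts trivially on $D_0$. Then $V$ is semistable over
$L$, and $I=r(I_K)$. The eigenvalues of $z$ are units away from $p$, so the
last assertion of the theorem follows from corollary \ref{fewprimes}.

The spaces $D_i$ are cut out by polynomials in $z$ with rational
coefficients. Hence they are stable under $\varphi$, $G$ and $C$, and each
of their characters is rational and realizable over all $\Q_\ell$. We have
\[
    \psi(r(w)x,r(w)y)=p^{\deg w}\psi(x,y)
    \qquad\text{and}\qquad
    r(w)N=p^{\deg w}Nr(w).
\]
It follows that $\psi$ is nondegenerate on $D_1$ and pairs $D_0$ with
$D_2$, that $z$ acts on $D_2$ by $p^d$, and that $N$ vanishes on
$D_1\oplus D_2$.

\medskip
\emph{The filtration.} The subobject $D_2$ has slope $-1$, and the Hodge
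filtration jumps only in degrees $-1$ and $0$. Weak admissibility gives
\[
    -\dim D_2\ \leq\ t_H(D_2)\ \leq\ t_N(D_2)=-\dim D_2.
\]
So $D_2$ is weakly admissible, and $D_2=D(V_2)$ for a subspace
$V_2\subset V$ stable under $G_K$ and $C$. Over $L$ it is a sum of copies
of $\Q_p(1)$. Put $V_1=V_2^\perp$. Then $G_L$ acts trivially on $V/V_1$,
and $V_1/V_2$ is crystalline over $L$ with $D(V_1/V_2)=D_1$.

\medskip
\emph{The abelian part.} Let $R$ be the product of the algebras
$C\ox S_\theta$, where $\theta$ runs over the constituents of $D_1$ up to
Galois conjugacy. It has a positive involution by example
\ref{positive}. The space $D_1$ is an $R$-isocrystal on which $\psi$ is a
compatible pairing. By theorem \ref{finite} and proposition \ref{polar},
\[
    (D_1,\psi)\cong(\DD(B),\psi_\lambda)
\]
for a quasi-polarized $R$-variety $B$. By proposition \ref{good}.2, we have
$V_1/V_2\cong V_p\Bc$ for an abelian scheme $\Bc$ over $\Oc_L$, where
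$\psi$ comes from a quasi-polarization and $R$ acts through
$\End^0(\Bc_0)$.

\medskip
\emph{The toric part.} The form $b(y,y')=\varepsilon\psi(Ny,y')$ on
$V/V_1$ has values in $\Q_p$, and is nondegenerate by purity. It is
symmetric, because $\psi(Nx,y)+\psi(x,Ny)=0$. It is compatible with the
positive involution $c\ox\gamma\mapsto c^*\ox\gamma^{-1}$ of $C\ox\Q[G]$.
By proposition \ref{lattice} we have $V/V_1=Y\ox\Q_p$, where $Y$ is stable
under $G$ and $C$, and $b$ is rational and positive definite on $Y$. We
put $X=Y$, and use $\psi$ to identify $V_2$ with $X^\vee\ox\Q_p(1)$. The
rationality of $b$ says that $N(Y)\subset X^\vee$. We have thus obtained a
marking.

\medskip
\emph{The descent.} By corollary \ref{semistable}, $(V,\psi)$ is the Tate
module over $L$ of a quasi-polarized abelian variety $A'$. The maps
$\beta_\gamma$ are rational. On the outer graded pieces this holds because
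$Y$ is $G$-stable, and on the middle piece by lemma \ref{linear}. Likewise
the elements of $C$ are rational, by proposition \ref{good}.1. By corollary
\ref{semistable} all these maps come from $\Hom^0$.

Lemma \ref{descent} now gives $A$ over $K$ with $V_pA\cong V$. The
quasi-polarization and the action of $C$ are defined over $L$ and commute
with $G_K$ on the Tate module. They are therefore defined over $K$.
\end{proof}

\begin{remark}
Every $G_K$-stable lattice in $V_pA$ is the integral Tate module of a
variety isogenous to $A$. So the theorem also determines the possible
$T_pA$. If $\psi$ is perfect on the lattice, we obtain a polarization of
degree prime to $p$. We make no claim about principal polarizations.
\end{remark}

\section{The Weil--Deligne representations}

To prescribe only $r$, we have to supply a Hodge filtration.

\begin{lemma}\label{filtration}
Let $D$ be an isocrystal over $L_0$ with slopes in $[-1,0]$ and a
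semilinear action of $G$, which is semisimple as an isocrystal with
$G$-action. Then $D\cong D(V)$ for a representation $V$ of $G_K$ which is
crystalline over $L$ with weights in $\{0,1\}$. If $D$ has a nondegenerate
$G$-equivariant pairing, then $V$ can be chosen to have a nondegenerate
alternating pairing into $\Q_p(1)$.
\end{lemma}

\begin{proof}
Suppose that $D$ is simple. By Hilbert's theorem 90, the $G$-stable
subspaces of $D\ox_{L_0}L$ correspond to the subspaces of the $K$-vector
space $D_K=(D\ox_{L_0}L)^G$. Let $\Fil^{-1}=D_K$ and $\Fil^1=0$, and let
$\Fil^0$ be any subspace of codimension $-t_N(D)$. Then $t_H(D)=t_N(D)$.
The maximal destabilizing subobject is $G$-stable, so it is all of $D$.
Thus $D$ is weakly admissible, and theorem \ref{Hodge}.1 gives $V$. If $D$
has a nondegenerate pairing, then $t_N(D)=-\frac12\dim D$. We take $\Fil^0$
Lagrangian, so that the pairing passes to $V$.

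In general we take direct sums. A semisimple object with a nondegenerate
pairing is a sum of nondegenerate simple objects and of dual pairs. For a
dual pair we use $V'\oplus V'^\vee(1)$.
\end{proof}

\begin{theorem}\label{WD}
For any prime $\ell$, the Weil--Deligne representations attached to
$V_\ell A$, for $A$ an abelian variety over $K$, are exactly the sums
$(Y\ox\mathrm{Sp}_2)\oplus\bigoplus_\theta\theta^{\oplus m_\theta}$
described in the introduction.
\end{theorem}

\begin{proof}
Let $A$ be given, with $Y$ and $\Bc$ as in the first paragraph of the proof
of theorem \ref{main}. For $\ell\neq p$ as well, the monodromy on
$V_\ell A$ is the bijection $v:Y\to X^\vee$ (\cite{Ra}), and $\tG$ acts on
the middle graded piece through $\End^0(\Bc_0)$ (\cite[section 2]{ST}).
The eigenvalues of $z$ split the filtration. We thus obtain
$Y\ox\mathrm{Sp}_2$ and the character of $\Bc_0$. The latter has the stated
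form by proposition \ref{morita}.1.

Conversely, $Y\ox\mathrm{Sp}_2$ is realized by the twist of a power of a
Tate curve by a stable lattice in $Y$. Let
$\chi=\sum m_\theta\theta$ be as stated, choose $L$ such that it factors
through $\tG$, and let $R$ be the product of the distinct $S_\theta$. By
proposition \ref{morita}.1, $\chi$ is the character of an $R$-variety $B$.
The averaging in the proof of proposition \ref{polar} gives a nondegenerate
compatible pairing on $\DD(B)$. Lemma \ref{filtration} provides $V$ with
$D(V)=\DD(B)$. It satisfies the conditions of theorem \ref{main}, since
$V_\ell B$ realizes $\chi$ over $\Q_\ell$.
\end{proof}

For direct summands, the conditions of rationality and duality disappear.

\begin{corollary}
A potentially crystalline representation $V$ of $G_K$ with weights in
$\{0,1\}$ is a direct summand of $V_pA$, for some $A$ over $K$ with
potentially good reduction, if and only if $r$ is semisimple and its
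Frobenius eigenvalues are Weil $q$-numbers.
\end{corollary}

\begin{proof}
Necessity follows from theorem \ref{main}. Conversely, $D(V)$ is an
$R$-isocrystal for a product $R$ of algebras $S_\theta$. Every finitely
generated module over $\Lambda_S\ox\Q_p$ is a summand of a free one. By the
proof of proposition \ref{morita}, we therefore have
$D(V)\oplus D'\cong\DD(B)$ for an $R$-variety $B$. By lemma
\ref{filtration}, $D'=D(V')$ for some $V'$. Put $U=V\oplus V'$. Then
$U\oplus U^\vee(1)$ has twice the character of $B$, and theorem \ref{main}
applies to it.
\end{proof}

\section{Examples in small dimension}

\begin{theorem}\label{elliptic}
A representation $V$ of $G_K$ of dimension $2$ over $\Q_p$ is the Tate
module of an elliptic curve over $K$ if and only if $\det V=\Q_p(1)$, it is
potentially semistable with weights $0$ and $1$, it is pure, and the
character of $r$ has rational values.
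\end{theorem}

\begin{proof}
We have to show that condition 3) of theorem \ref{main} follows from the
others. If $r$ is reducible over $\overline{\Q}_p$, its image spans a
commutative algebra and the claim is clear.

Otherwise $D(V)=D_1$, and the character $\theta$ of $r$ is irreducible.
The algebra $S=S_\theta$ has center $\Q$, and $m_S=1$. Then $\Lambda_S$ is
split at $p$ by proposition \ref{morita}.3, and at the real place by lemma
\ref{real}. By corollary \ref{fewprimes}, it can only be ramified at a
prime $\ell\neq p$ with $v_\ell(|I|)>v_\ell(q-1)$, where $I=r(I_K)$.

The elements of $I$ have determinant $1$ and rational trace, so their
orders divide $4$ or $6$. Hence $\ell\in\{2,3\}$. If $p\leq3$, this leaves
one prime. If $p\geq5$, then $I$ is cyclic. Both primes divide its order
only when $|I|=6$, and then $\ell=2$ is excluded because $q$ is odd. So
$\Lambda_S$ is ramified at one place at most. The sum of its invariants is
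zero, so it is split. We conclude by proposition \ref{morita}.2.
\end{proof}

From dimension $4$ on, the third condition is needed. In the tame case
this is the phenomenon behind the condition of Tate type in \cite{Vo2}.
The next example shows that wild inertia can either remove the obstruction
or preserve it.

\begin{example}\label{counter}
Let $K=\Q_p$, and let
\[
    p=5,\quad\pi=\tfrac12(1+3\sqrt{-11})
    \qquad\text{or}\qquad
    p=11,\quad\pi=\tfrac12(13+3\sqrt{-35}).
\]
In both cases $\pi\bar\pi=p^2$, the primes $3$ and $p$ split in $\Q(\pi)$,
and $\pi\equiv-1\bmod3$. Embed $\pi$ as a unit of $\Z_p$. As
$\Q_p(\zeta_3)$ is the unramified quadratic extension of $\Q_p$, we can
write $\pi=b\,\sigma(b)$ with $b\in\Z_p[\zeta_3]^\times$ and $\sigma$ the
conjugation.

Let $G_K$ act on $U=\Q_p(\zeta_3)$ as follows: inertia acts by a tame
character of order $3$, and a Frobenius $w$ acts by $b\sigma$. Then
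\[
    V=U\oplus U^\vee(1)
\]
satisfies conditions 1) and 2) of theorem \ref{main}. Its character is the
sum of two conjugate irreducible characters, with field $\Q(\pi)$, on which
$w^2$ acts by $\pi$ and $\bar\pi$. By proposition \ref{cyclic} their index
above $3$ is $2$. So $V$ is not the Tate module of an abelian surface over
$\Q_p$, whereas $V\oplus V$ is that of an abelian fourfold.

Now let $Y=\Q(\zeta_p)$, on which $G_K$ acts by a ramified character of
order $p$ that is trivial on $w$. The representation $V\ox_\Q Y$ satisfies
1) and 2), and its inertia group is cyclic of order $3p$. Its character is
one Galois orbit with multiplicity one, with field $\Q(\pi,\zeta_p)$. The
local degree of this field above $3$ is $f=4$ if $p=5$, and $f=5$ if
$p=11$. By proposition \ref{cyclic} the index above $3$ is the order of
$(-1)^f$, and no other prime has to be checked. Consequently $V\ox Y$ is
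the Tate module of an abelian variety of dimension $8$ if $p=5$, and is not
a Tate module if $p=11$.
\end{example}


\appendix
\chapter{Quoted results}

A \emph{Weil $p^d$-number} is an algebraic integer all of whose complex
absolute values equal $p^{d/2}$. For the first theorem see \cite{Ta2} and
\cite{WM}.

\begin{theorem}[Honda--Tate]\label{HT}
The Frobenius endomorphism gives a bijection $B_\pi\leftrightarrow\pi$
between isogeny classes of simple abelian varieties over $\F_{p^d}$ and
conjugacy classes of Weil $p^d$-numbers. The algebra
$\Ec_\pi=\End^0(B_\pi)$ is a central division algebra over $\Q(\pi)$. Its
invariant is $1/2$ at the real places,
$[\Q(\pi)_v:\Q_p]\,v(\pi)/v(p^d)$ at $v\mid p$, and $0$ elsewhere. Its
trace on $\DD(B_\pi)$, and on $V_\ell B_\pi$ for $\ell\neq p$, is
$\Trd_{\Ec_\pi/\Q}$. For any $B$ and $B'$ over $\F_{p^d}$,
\[
    \Hom^0(B,B')\ox\Q_p=\Hom_\varphi(\DD(B),\DD(B')).
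\]
\end{theorem}

The next statement can be found in \cite[section 32]{Re}.

\begin{theorem}[Albert--Brauer--Hasse--Noether]\label{ABHN}
The index of a central simple algebra over a number field is the least
common multiple of its local indices. Each local index is the order of the
local invariant in $\Q/\Z$, and the local invariants have sum zero.
\end{theorem}

From here on, $L$ is a finite Galois extension of $K$.

\begin{theorem}\label{Hodge}
\leavevmode
\begin{enumerate}
  \item {\upshape(\cite{CF})} The functor $D$ is a tensor equivalence from
  the representations of $G_K$ that are semistable over $L$ to the weakly
  admissible filtered $(\varphi,N,\Gal(L/K))$-modules.
  \item {\upshape(\cite{Ta1}, \cite{Fo1}, \cite[corollary 2.2.6]{Ki})} The
  functor $V_p$ is an equivalence from $p$-divisible groups $\Gc$ over
  $\Oc_L$ up to isogeny to crystalline representations of $G_L$ with
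  weights in $\{0,1\}$. There is a natural isomorphism
  $D(V_p\Gc)\cong\DD(\Gc_0)$, compatible with duality.
  \item {\upshape(\cite[example 3.11]{BK})} For an abelian scheme $\Bc$
  over $\Oc_L$, the Kummer map identifies $\Bc(L)\ox\Q$ with the
  crystalline classes in $H^1(G_L,V_p\Bc)$.
\end{enumerate}
\end{theorem}

The following combines \cite[theorem 1.2.1]{Ka} with Grothendieck's
existence theorem.

\begin{theorem}[Serre--Tate]\label{SerreTate}
Formal abelian schemes over $\Oc_L$ are equivalent to abelian varieties $B$
over the residue field together with a lift of $B[p^\infty]$. A formal
abelian scheme to which a polarization of $B$ lifts is algebraic. So is
every homomorphism between the completions of two abelian schemes.
\end{theorem}

A \emph{polarization} of a split $1$-motive $M$ is a symmetric morphism
$\lambda:M\to M^\vee$ which induces a polarization of $\Bc$ and an
isomorphism $Y\ox\Q\cong X\ox\Q$, and for which
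$\langle v(y),\lambda y'\rangle$ is positive definite. For the last theorem
see \cite[chapters II and III]{FC} and \cite[section 4]{Ra}.

\begin{theorem}[Mumford, Raynaud, Faltings--Chai]\label{uniform}
Abelian varieties over $L$ with split semistable reduction are equivalent
to split $1$-motives that admit a polarization. The equivalence respects
duality, polarizations, Tate modules with their Weil pairings, and
conjugation by automorphisms of $L$.
\end{theorem}


\end{document}
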